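\documentclass[reqno,10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cF}{\mathcal F}
\newcommand{\cX}{\mathcal X}
\newcommand{\eps}{\varepsilon}
\newcommand{\SL}{\mathrm{SL}}
\DeclareMathOperator{\tr}{tr}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Quasi-Periodic Borg and Hochstadt Theorems]{Quasi-Periodic Generalizations of the Theorems of Borg and Hochstadt, and Cantor Spectrum for All Irrational Frequencies}
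\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider Schr\"odinger operators on the line with a real-analytic quasi-periodic potential having two basic frequencies, and real-analytic Jacobi operators over an irrational rotation. We prove that the Lyapunov exponent vanishes on the interior of the spectrum. No assumption is made on the size of the coefficients or on the arithmetic of the frequencies. These operators are therefore reflectionless on every interval in their spectrum, and the theorems of Borg and Hochstadt hold for them under the spectral hypothesis alone.

It also follows that a positive Lyapunov exponent forces Cantor spectrum for every irrational frequency. For discrete Schr\"odinger operators, Goldstein and Schlag had proved this for almost every frequency. Moreover, for every irrational frequency, Cantor spectrum is generic in the $C^r$, $C^\infty$, and analytic categories, and uniform hyperbolicity is dense among the $\SL(2,\R)$ cocycles of these classes that are homotopic to a constant.

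The proof uses Avila's quantization of the acceleration, a variational identity for boundary values of Weyl--Titchmarsh matrices, and Kotani theory.
\end{abstract}

\maketitle

\section{Introduction}\label{s1}

In \cite{BGMS}, Belokolos, Gesztesy, Makarov, and Sakhnovich extended the uniqueness theorems of Borg and Hochstadt to matrix-valued Schr\"odinger operators. They stressed that these theorems rest on the potential being reflectionless, and that periodicity is only one way of securing this. They also cautioned that for quasi-periodic coefficients the reflectionless property cannot in general be read off from the spectrum, pointing to the gapless localized operators of Chulaevsky and Sinai \cite{CS89}. We show here that it can be read off from the spectrum if the coefficients are analytic and the number of frequencies is the smallest nontrivial one.

We first recall the classical results. For $E_0<E_1<\dots<E_{2n}$, let
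\begin{equation}
\Sigma_n=\bigcup_{j=0}^{n-1}[E_{2j},E_{2j+1}]\cup[E_{2n},\infty).
\end{equation}

\begin{theorem}[\cite{Bo46}, \cite{Ho65}]\label{t1.1}
Let $q\in L^1_{\rm loc}(\R)$ be real-valued and periodic. If $-d^2/dx^2+q$ has spectrum $\Sigma_0$, then $q=E_0$ a.e. If it has spectrum $\Sigma_1$, then for some $x_0\in\R$ and a.e.\ $x$,
\begin{equation}\label{lame}
q(x)=\tfrac13(E_0+E_1+E_2)+2\wp(x+\omega_3+x_0).
\end{equation}
\end{theorem}

Here $\wp$ is the Weierstrass function determined by $\Sigma_1$, and $\omega_3$ is its imaginary half-period. By \cite[Theorem 1.5]{BGMS}, both conclusions hold with ``reflectionless'' in place of ``periodic''.

Throughout, $\T=\R/\Z$, and $\C_\pm$ are the open upper and lower half-planes. We study the following operators.

\begin{hypothesis}\label{h1.2}
Let $\alpha\in\R$ be irrational, and assume one of the following.

$(S)$ $\Theta=\T^2$, $\nu=(1,\alpha)$, $V\colon\Theta\to\R$ is real-analytic, and
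\begin{equation}
H_\theta=-\frac{d^2}{dx^2}+q_\theta\ \text{ in } L^2(\R),\qquad q_\theta(x)=V(\theta+x\nu),\quad\theta\in\Theta.
\end{equation}

$(J)$ $\Theta=\T$, $\nu=\alpha$, $V\colon\Theta\to\R$ and $a\colon\Theta\to(0,\infty)$ are real-analytic, and
\begin{equation}
(H_\theta u)(n)=a_nu(n+1)+a_{n-1}u(n-1)+q_\theta(n)u(n)\ \text{ in } \ell^2(\Z),
\end{equation}
where $a_n=a(\theta+n\nu)$ and $q_\theta(n)=V(\theta+n\nu)$, $\theta\in\Theta$.
\end{hypothesis}

In case $(S)$, any two rationally independent frequencies can be brought to the form $(1,\alpha)$ by rescaling $x$. In both cases the spectrum $\Sigma$ of $H_\theta$ is independent of $\theta$ and has no isolated points. We write $L(E)$ for the Lyapunov exponent. A \emph{Cantor set} is a closed, nowhere dense, possibly unbounded set without isolated points.

Our principal result is the following.

\begin{theorem}\label{t1.3}
Assume Hypothesis \ref{h1.2}. Then $L(E)=0$ at every interior point $E$ of $\Sigma$. For every $\theta\in\Theta$, the operator $H_\theta$ is reflectionless on the interior of $\Sigma$, and its spectrum there is purely absolutely continuous of multiplicity two.
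\end{theorem}

The first consequence is the quasi-periodic form of Theorem \ref{t1.1}.

\begin{theorem}\label{t1.4}
Assume Hypothesis \ref{h1.2}\,$(S)$ and let $\theta\in\Theta$.

$(i)$ If $\Sigma=\Sigma_0$, then $V\equiv E_0$.

$(ii)$ If $\Sigma=\Sigma_1$, then $q_\theta$ is of the form \eqref{lame}.

$(iii)$ If $\Sigma$ has finitely many gaps, then $q_\theta$ is an algebro-geometric finite-gap potential, and hence solves a stationary KdV equation.

$(iv)$ If $q_\theta$ is nonconstant and extends to an entire function, then $\Sigma$ has infinitely many gaps. This applies to every nonconstant trigonometric polynomial $V$.

\noindent Under Hypothesis \ref{h1.2}\,$(J)$, $\Sigma$ is an interval only if $a$ and $V$ are constant.
\end{theorem}

Read in the opposite direction, Theorem \ref{t1.3} produces spectral gaps.

\begin{theorem}\label{t1.5}
Assume Hypothesis \ref{h1.2}. Then $\{E\in\Sigma\mid L(E)>0\}$ is nowhere dense. In particular, $\Sigma$ is a Cantor set if $L>0$ on $\Sigma$. In case $(J)$ with $a\equiv1$, $\Sigma$ is a Cantor set for every irrational $\alpha$ in each of the following situations.

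$(i)$ $V=\lambda v$, where $v$ is any nonconstant real-analytic function and $|\lambda|>\lambda_0(v)$.

$(ii)$ $V(\theta)=\sum_{|j|\le d}c_je^{2\pi ij\theta}$, where $d\ge1$ and $|c_d|\ge1$.
\end{theorem}

The next result needs no assumption on the Lyapunov exponent.

\begin{theorem}\label{t1.6}
Fix an irrational $\alpha$ and, in case $(J)$, the function $a$. Let $\cX$ be a Fr\'echet space of real-valued functions which is continuously embedded in $C(\Theta)$, contains the real trigonometric polynomials, and has a dense set of real-analytic elements. Then $\Sigma$ is a Cantor set for all $V$ in a dense $G_\delta$ subset of $\cX$.
\end{theorem}

For instance, $\cX$ may be $C^r(\Theta)$ with $r\in\{1,2,\dots,\infty\}$, or the space of real functions with a bounded holomorphic extension to a fixed complex neighborhood of $\Theta$. The corresponding statement for general cocycles is Corollary \ref{c3.8}.

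\begin{remark}
We compare these results with the closest earlier work known to us.

$(i)$ Goldstein and Schlag \cite{GS11} proved that a positive Lyapunov exponent implies Cantor spectrum for discrete analytic Schr\"odinger operators and almost every $\alpha$. Their proof requires a Diophantine condition and removes a further set of frequencies depending on $V$.

$(ii)$ For all irrational $\alpha$, Cantor spectrum was established for the almost Mathieu operator by Avila and Jitomirskaya \cite{AJ09}, following Puig \cite{Pu04}. This is the Ten Martini Problem. Ge, Jitomirskaya, and You \cite{GJY} extended the result within the class of type I operators, for which the first nonzero value of the acceleration (see Section \ref{s2}) is one. Theorem \ref{t1.5} has no restriction on the acceleration. On the other hand, \cite{AJ09} and \cite{GJY} also treat subcritical energies, that is, energies in $\Sigma$ at which both $L$ and the acceleration vanish.

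$(iii)$ Generic Cantor spectrum in the $C^0$ topology is due to Avila, Bochi, and Damanik \cite{ABD09}. In the analytic topology, Eliasson \cite{El92} obtained it for Diophantine frequencies at small coupling or high energy. In that regime he also showed that $L=0$ on $\Sigma$, so Theorem \ref{t1.4} was available for small potentials with Diophantine frequencies.

$(iv)$ One cannot add a frequency in case $(J)$. Confirming the picture of \cite{CS89}, Goldstein, Schlag, and Voda \cite{GSV19} exhibited discrete Schr\"odinger operators with large analytic potentials on $\T^2$ whose spectrum is a single interval on which $L>0$.

$(v)$ The interior of $\Sigma$ can be nonempty for aperiodic coefficients, as two-gap potentials show. We do not decide which individual potentials have intervals of subcritical spectrum.
\end{remark}

Section \ref{s2} collects the facts we need on Weyl--Titchmarsh functions and analytic cocycles. Section \ref{s3} is the core of the paper. There we show that the acceleration of a monotone analytic family vanishes on an open dense set of parameters. Section \ref{s4} deduces Theorems \ref{t1.3}--\ref{t1.6}.

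\section{Preliminaries on Weyl--Titchmarsh Theory\\ and Analytic Cocycles}\label{s2}

Let $H$ be a Schr\"odinger operator with bounded continuous potential, or a bounded Jacobi operator with $\inf a_n>0$. For nonreal $z$, let $u_\pm$ be nonzero solutions of $Hu=zu$ that are square integrable at $\pm\infty$. In the two cases, respectively, put
\begin{equation}
m_\pm(z)=\frac{u_\pm'(0)}{u_\pm(0)},\qquad m_\pm(z)=-a_0\frac{u_\pm(1)}{u_\pm(0)}.
\end{equation}
Then $\pm m_\pm$ are Herglotz functions, and $G=(m_--m_+)^{-1}$ is the diagonal Green's function at the origin.

\begin{definition}\label{d2.1}
$H$ is \emph{reflectionless} on an open set $U\subseteq\R$ if the function equal to $m_+$ on $\C_+$ and to $m_-$ on $\C_-$ extends holomorphically through $U$.
\end{definition}

The extension has positive imaginary part. Hence
\begin{equation}\label{Gimag}
G(E+i0)=\frac{i}{2\Im m_+(E+i0)}\in i(0,\infty),\qquad E\in U.
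\end{equation}
The $2\times2$ Weyl--Titchmarsh matrix then extends continuously to $U$ with positive definite imaginary part. Thus the spectrum in $U$ is purely absolutely continuous of multiplicity two.

\begin{lemma}\label{l2.2}
Suppose the coefficients of $H_j$ are uniformly bounded and converge locally uniformly to those of $H$. If every $H_j$ is reflectionless on $U$, then so is $H$.
\end{lemma}

\begin{proof}
The Weyl--Titchmarsh functions converge on $\C\setminus\R$. Their extensions to $\C_+\cup U\cup\C_-$ take values in $\C_+$ and hence form a normal family.
\end{proof}

\begin{theorem}[\cite{Ko84}, \cite{Si83}, \cite{Mi86}]\label{t2.3}
Assume Hypothesis \ref{h1.2}. If $L=0$ on an open set $U\subseteq\R$, then every $H_\theta$ is reflectionless on $U$.
\end{theorem}

Kotani's theorem is usually stated as the equality $m_+(E+i0)=\overline{m_-(E+i0)}$ for a.e.\ $\theta$ and a.e.\ $E\in U$. We recall how the version above follows. For such $\theta$, the Herglotz function $m_+-m_-$ has argument $\pi/2$ a.e.\ on $U$. By its exponential representation, it continues holomorphically through $U$. The measures of $m_+$ and $-m_-$ are therefore absolutely continuous on $U$, with the same real-analytic density. This gives the continuation in Definition \ref{d2.1}, and Lemma \ref{l2.2} extends it to all $\theta$.

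We turn to cocycles. Fix an irrational $\beta$. For $A\in C(\T,\SL(2,\C))$ and $n\ge1$, put
\[
A_n(t)=A(t+(n-1)\beta)\cdots A(t),\qquad A_{-n}(t)=A_n(t-n\beta)^{-1},\qquad A_0=1,
\]
and let $L(A)=\lim_{n\to\infty}n^{-1}\int_\T\ln\|A_n(t)\|\,dt$.

The cocycle is \emph{uniformly hyperbolic} if $\C^2$ splits into two continuous invariant line fields, the stable and the unstable one, which are contracted at a uniform exponential rate as $n\to+\infty$ and $n\to-\infty$, respectively. We write $\Pi(t)$ for the projection onto the unstable line along the stable line, so that
\begin{equation}\label{inv}
\Pi(t+n\beta)=A_n(t)\Pi(t)A_n(t)^{-1}.
\end{equation}

We use the following standard facts (see \cite{DFLY}, \cite{AJS14}). Uniform hyperbolicity holds if and only if no orbit $(A_n(t)v)_{n\in\Z}$ with $v\ne0$ is bounded. It is an open condition in $C(\T,\SL(2,\C))$, with locally uniform constants. The projection $\Pi$ depends continuously on $A$. It depends holomorphically on any parameter on which $A$ depends holomorphically, including $t$.

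\begin{theorem}[\cite{BJ02}, \cite{AJS14}, \cite{Av15}]\label{t2.4}
Let $A$ be a holomorphic map from a strip $\{t\in\C/\Z\mid|\Im t|<h\}$ to $\SL(2,\C)$.

$(i)$ $L(A)$ is continuous with respect to locally uniform convergence on the strip.

$(ii)$ The function $y\mapsto L(A(\cdot+iy))$ is convex and piecewise affine on $(-h,h)$, with slopes in $2\pi\Z$.

$(iii)$ If this function is positive and affine near $y_0$, then $A(\cdot+iy_0)$ is uniformly hyperbolic.
\end{theorem}

Parts $(ii)$ and $(iii)$ are Theorems 5 and 6 of \cite{Av15}. The right derivative at $y=0$, divided by $2\pi$, is the \emph{acceleration} $\kappa(A)\in\Z$. It is an infimum of difference quotients, and hence upper semicontinuous by $(i)$. If $A$ is real on $\T$, the function in $(ii)$ is even. In that case $\kappa(A)\ge0$, and
\begin{equation}\label{reg}
\kappa(A)=0\text{ and }L(A)>0\quad\Longrightarrow\quad A\text{ is uniformly hyperbolic.}
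\end{equation}

Next we record the well-known formula for the derivative of $L$.

\begin{lemma}\label{l2.5}
Let $A^s$ be uniformly hyperbolic and holomorphic in a parameter $s$. Then $L(A^s)$ is harmonic in $s$, with differential
\begin{equation}\label{dL}
dL(A^s)=\Re\bigg(\int_\T\tr\big(\Pi^s(A^s)^{-1}\partial_sA^s\big)\,dt\;ds\bigg).
\end{equation}
\end{lemma}

\begin{proof}
Complex line bundles over $\T$ are trivial. Locally in $s$, the unstable line is therefore spanned by a vector $u(t)$ that is continuous in $t$ and holomorphic in $s$. Write $Au=\lambda\,u(\cdot+\beta)$, so that $L=\int_\T\ln|\lambda|\,dt$, and write $\Pi\,\partial_su=\gamma u$. Differentiating the first relation and applying $\Pi A^{-1}$ gives
\[
\partial_s\lambda/\lambda=\tr(\Pi A^{-1}\partial_sA)+\gamma-\gamma(\cdot+\beta).
\]
Now integrate over $\T$.
\end{proof}

Applying \eqref{dL} to $A(\cdot+s)$ shows that the slope in Theorem \ref{t2.4}\,$(ii)$ is continuous among uniformly hyperbolic analytic cocycles. It is therefore locally constant there.

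For $u,v\in\C^2$, put
\begin{equation}
[u,v]=u_1v_2-u_2v_1,\qquad\cQ(v)=\Im(v_1\overline{v_2})=\tfrac1{2i}[v,\overline v].
\end{equation}
The form $\cQ$ is preserved by $\SL(2,\R)$.

\begin{lemma}\label{l2.6}
Let $A\in C(\T,\SL(2,\C))$ and $\delta>0$. Suppose that $\cQ(A(t)v)\ge\cQ(v)+\delta|v|^2$ for all $t$ and $v$. Then $A$ is uniformly hyperbolic, $\cQ$ is positive on nonzero unstable vectors, and
\begin{equation}\label{bounds}
\|\Pi\|\le\delta^{-1},\qquad\|A_n(1-\Pi)\|=\|\Pi A_n^{-1}\|\le\delta^{-3/2},\quad n\ge0.
\end{equation}
\end{lemma}

\begin{proof}
Along an orbit $v_n=A_n(t)v$ one has
\begin{equation}\label{telescope}
\cQ(v_N)-\cQ(v_M)\ge\delta\sum_{M\le n<N}|v_n|^2.
\end{equation}
A bounded orbit is thus square summable. The left side then tends to zero as $N,-M\to\infty$, so $v=0$. This proves uniform hyperbolicity.

Let $v$ be a stable and $u$ an unstable unit vector at $t$. By \eqref{telescope},
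\[
-\cQ(v)\ge\delta\sum_{n\ge0}|v_n|^2,\qquad\cQ(u)\ge\delta\sum_{n<0}|u_n|^2>0.
\]
Hence $|v_n|\le\delta^{-1/2}$ for $n\ge0$, and $\cQ(u)-\cQ(v)\ge\delta$. The Hermitian form $\cQ$ has norm $1/2$, and $uu^*-vv^*$ has trace norm $2|[u,v]|$. Thus $|[u,v]|\ge\delta$, and $\|\Pi\|=\|1-\Pi\|=|[u,v]|^{-1}\le\delta^{-1}$. Finally, $\Pi A_n^{-1}$ is the adjugate of $A_n(1-\Pi)$, and taking adjugates preserves the norm of $2\times2$ matrices.
\end{proof}

We conclude this section with the cocycles attached to Hypothesis \ref{h1.2}. In case $(S)$, let $\beta=\alpha$, and let $A(z,t)$ map $(u(0),u'(0))$ to $(u(1),u'(1))$ for solutions of $H_{(0,t)}u=zu$. In case $(J)$, let $\beta=2\alpha$ and
\begin{equation}\label{jacobi}
A(z,t)=T(z,t+\alpha)T(z,t),\qquad
T(z,t)=\frac1{a(t)}\begin{pmatrix}z-V(t)&-1\\a(t)^2&0\end{pmatrix}.
\end{equation}
Here $T(z,t)$ maps $(u(0),a_{-1}u(-1))$ to $(u(1),a_0u(0))$ for solutions of $H_tu=zu$.

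In both cases $A$ is entire in $z$ and holomorphic for $t$ in a strip. The exponent $L(A(E,\cdot))$ equals $L(E)$ in case $(S)$ and $2L(E)$ in case $(J)$. For real $E$, the loop $A(E,\cdot)$ is homotopic to a constant in $\SL(2,\R)$. To see this, shrink the interval $[0,1]$ to a point in case $(S)$, and deform $(a,V)$ to $(1,0)$ in case $(J)$.

Let $u$ be the solution with initial vector $v$. Green's formula gives
\begin{align}
[\partial_EA(E,t)v,A(E,t)v]&=\int_0^1u^2\,dx,\qquad E\in\R,\ v\in\R^2,\label{mono}\\
\cQ(A(z,t)v)-\cQ(v)&=\int_0^1\Im(z-q)\,|u|^2\,dx,\qquad z\in\C,\ v\in\C^2,\label{green}
\end{align}
for $t\in\T$. In case $(J)$ the integrals are replaced by sums over $n=0,1$. Formula \eqref{green} also holds for complex-valued potentials $q$. Finally, by Johnson's theorem \cite{Jo86} (see \cite{Ma14} for Jacobi operators),
\begin{equation}\label{johnson}
\Sigma=\{E\in\R\mid A(E,\cdot)\text{ is not uniformly hyperbolic}\}.
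\end{equation}

\section{Monotone Families of Analytic Cocycles}\label{s3}

In this section we work with general families that are monotone in a parameter (compare \cite{AK15}).

\begin{hypothesis}\label{h3.1}
Let $\beta$ be irrational and $J\subseteq\R$ an open interval. Let $A(z,t)$ be an $\SL(2,\C)$-valued function, holomorphic near $J\times\T$ in $\C\times(\C/\Z)$ and real on $J\times\T$. Suppose that for every $E\in J$ the loop $A(E,\cdot)$ is homotopic to a constant in $\SL(2,\R)$, and
\begin{equation}\label{monoh}
[\partial_EA(E,t)v,A(E,t)v]>0,\qquad t\in\T,\ v\in\R^2\setminus\{0\}.
\end{equation}
\end{hypothesis}

We abbreviate $L(z,y)=L(A(z,\cdot+iy))$ and $\kappa(E)=\kappa(A(E,\cdot))$.

\begin{theorem}\label{t3.2}
Assume Hypothesis \ref{h3.1}. Then $\{E\in J\mid\kappa(E)=0\}$ is open and dense in $J$.
\end{theorem}

Openness follows from upper semicontinuity. To prove density, we assume from now until the end of the proof that
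\begin{equation}\label{contra}
\kappa\ge1\text{ on a nonempty open interval }J_0\subseteq J.
\end{equation}

We will compare four versions of $\Pi$ at a real energy $E$. Two are the boundary values at $E\pm i0$ for real $t$, and two are the values on the circles $\Im t=\pm\eps$. They satisfy a linear identity (Lemma \ref{l3.5}), which implies a quadratic one (Lemma \ref{l3.6}). Together these identities contradict the homotopy assumption.

\begin{lemma}\label{l3.3}
There exist an integer $k\ge1$, numbers $\eps,c>0$, and an open disk $D$ centered in $J_0$ such that $A$ is holomorphic near $K=\overline D\times\{|\Im t|\le2\eps\}$ and the following hold, where $I=D\cap\R$ and $D_\pm=D\cap\C_\pm$.

$(i)$ For $z\in\overline D$, the cocycles $A(z,\cdot\pm i\eps)$ are uniformly hyperbolic, and $\partial_yL(z,\pm\eps)=\pm2\pi k$.

$(ii)$ For $E\in I$, one has $L(E,\pm\eps)=L(E,0)+2\pi k\eps$.

$(iii)$ For $z\in D_+$ and $t\in\T$, one has $\cQ(A(z,t)v)\ge\cQ(v)+c\,(\Im z)|v|^2$.

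$(iv)$ For $z\in D_+$, the function $L(z,\cdot)$ is constant near $0$.
\end{lemma}

\begin{proof}
Let $k$ be the minimum of $\kappa$ on $J_0$, attained at $E_*$. By Theorem \ref{t2.4}\,$(ii)$, if $\eps$ is small, then $L(E_*,y)=L(E_*,0)+2\pi k|y|$ for $|y|\le2\eps$. Theorem \ref{t2.4}\,$(iii)$ gives $(i)$ at $z=E_*$. Uniform hyperbolicity is open and the slope is locally constant, so $(i)$ holds on a small closed disk about $E_*$. We choose it with $I\subseteq J_0$.

For $E\in I$, the even convex function $L(E,\cdot)$ has right slope at least $2\pi k$ at $0$, and slope $2\pi k$ at $\eps$. This proves $(ii)$.

Denote the quadratic form in \eqref{monoh} by $b(v)$. Taylor expansion gives
\[
\cQ(A(E+i\eta,t)v)-\cQ(v)=\eta\big(b(\Re v)+b(\Im v)\big)+O(\eta^2|v|^2).
\]
Hence $(iii)$ holds after shrinking $D$.

Let $z\in D_+$. By Lemma \ref{l2.6}, the unstable line is spanned by $(m(t),1)$, where $m$ is holomorphic near $\T$ and $\Im m>0$. For small $y$ we thus have
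\[
L(z,y)=\int_\T\ln|\lambda(t+iy)|\,dt,\qquad\lambda=A_{21}m+A_{22}.
\]
If $\cQ(v)>0$ and a matrix $B$ does not decrease $\cQ$, then the second component of $Bv$ is nonzero. Hence $\lambda$ has no zeros on $\T$ while we deform first $m$ linearly to $i$, then $z$ vertically to $\Re z$, and finally $A(\Re z,\cdot)$ to a constant within $\SL(2,\R)$. So $\lambda$ has winding number zero, and $\ln\lambda$ is holomorphic near $\T$. Cauchy's theorem now gives $(iv)$.
\end{proof}

By Lemmas \ref{l2.6} and \ref{l3.3} and complex conjugation, $\Pi(z,t)$ is defined on the union of the three disjoint sets
\[
Y^0=(D\setminus\R)\times\T,\qquad Y^\pm=D\times(\T\pm i\eps),
\]
and it satisfies
\begin{equation}\label{sym}
\Pi(\overline z,\overline t)=\overline{\Pi(z,t)}.
\end{equation}
Let $\cF$ be the space of continuous functions $f$ on $Y^0\cup Y^+\cup Y^-$ that are holomorphic in $z$ and satisfy
\[
\|f\|_\cF=\sup_{Y^0}|\Im z|^3|f|+\sup_{Y^+\cup Y^-}|f|<\infty.
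\]
By \eqref{bounds}, the entries of $\Pi$ and their pairwise products belong to $\cF$. For $f\in\cF$ we introduce the means
\[
f^0(z)=\int_\T f(z,t)\,dt,\qquad f^\pm(z)=\int_\T f(z,t\pm i\eps)\,dt.
\]
The functions $f^\pm$ are holomorphic on $D$. The function $f^0$ is holomorphic on $D\setminus\R$ and has boundary values on $I$ in the sense of distributions \cite[Theorem 3.1.11]{Hor}. Explicitly, extend $\phi\in C_0^\infty(I)$ to $\widetilde\phi\in C_0^\infty(D)$ with $\overline\partial\widetilde\phi=O(|\Im z|^3)$. Then Stokes' theorem gives
\begin{equation}\label{stokes}
\langle f^0(\cdot\pm i0),\phi\rangle=\pm2i\int_{D_\pm}f^0\;\overline\partial\widetilde\phi\;d^2z.
\end{equation}
We define a distribution on $I$ by
\begin{equation}\label{Delta}
\Delta[f]=f^0(\cdot+i0)+f^0(\cdot-i0)-f^+-f^-.
\end{equation}

\begin{lemma}\label{l3.4}
Let $f_j,f\in\cF$. If $f_j\to f$ pointwise and $\sup_j\|f_j\|_\cF<\infty$, then $\Delta[f_j]\to\Delta[f]$ as distributions. If $p$ is bounded and holomorphic on $D$, then $\Delta[pf]=p\,\Delta[f]$.
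\end{lemma}

\begin{proof}
The first claim follows from \eqref{stokes} by dominated convergence. For the second, use $p\widetilde\phi$ as the extension of $p\phi$.
\end{proof}

\begin{lemma}\label{l3.5}
For every $2\times2$ matrix function $X(z,t)$ holomorphic near $K$,
\begin{equation}\label{linear}
\Delta[\tr(\Pi X)]=0.
\end{equation}
\end{lemma}

\begin{proof}
First let $X=w(t)$ be a trigonometric polynomial whose values on $\T$ are real and traceless. For small real $s$ put $A^s=Ae^{sw}$, and denote the associated objects by $L_s(z,y)$ and $\Pi^s$. Note that $(A^s)^{-1}\partial_sA^s=w$.

Property $(i)$ of Lemma \ref{l3.3} persists for $A^s$ by compactness. Property $(iii)$ persists with $c/2$ in place of $c$, because $e^{sw(t)}$ preserves $\cQ$ for $t\in\T$. A convex function lies above its tangent lines, so $(i)$ yields
\[
L_s(E,0)\ge L_s(E,\pm\eps)-2\pi k\eps,\qquad E\in I.
\]
By $(ii)$, equality holds for $s=0$. Hence, for $0\le\phi\in C_0^\infty(I)$, the function
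\[
\Phi(s)=\int_I\phi(E)\big(2L_s(E,0)-L_s(E,\eps)-L_s(E,-\eps)\big)\,dE
\]
has a minimum at $s=0$.

We show that $\Phi$ is differentiable. Put $f_s=\tr(\Pi^sw)$. These functions are bounded in $\cF$ by \eqref{bounds}, and they are pointwise continuous in $s$. For $E\in\operatorname{supp}\phi$ and small $\eta>0$, Lemma \ref{l2.5} and \eqref{sym} give
\begin{align*}
2\,\partial_sL_s(E+i\eta,0)&=f_s^0(E+i\eta)+f_s^0(E-i\eta),\\
\partial_s\big(L_s(E,\eps)+L_s(E,-\eps)\big)&=f_s^+(E)+f_s^-(E).
\end{align*}
Subtract these identities, integrate against $\phi$, integrate in $s$, and let $\eta\downarrow0$. On the left side we use Theorem \ref{t2.4}\,$(i)$. On the right side we use dominated convergence, since \eqref{stokes}, applied to $f_s^0(\cdot\pm i\eta)$, bounds the pairings with $\phi$ uniformly in $s$ and $\eta$. The result is
\[
\Phi(s)-\Phi(0)=\int_0^s\langle\Delta[f_\sigma],\phi\rangle\,d\sigma.
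\]
The integrand is continuous by Lemma \ref{l3.4}. Thus $\langle\Delta[f_0],\phi\rangle=\Phi'(0)=0$. Nonnegative test functions span $C_0^\infty(I)$, so \eqref{linear} holds for $X=w$.

By linearity, \eqref{linear} holds for all traceless trigonometric polynomials. If $X=p(t)$ is a scalar trigonometric polynomial, then $\tr(\Pi X)=p$, and the four means in \eqref{Delta} coincide. So \eqref{linear} holds in this case too. A general $X$ has a Fourier series $\sum_jX_j(z)e^{2\pi ijt}$ with holomorphic coefficients, which converges uniformly on $\overline D\times\{|\Im t|\le\eps\}$. Both parts of Lemma \ref{l3.4} now give \eqref{linear}.
\end{proof}

\begin{lemma}\label{l3.6}
Let $X$ be as in Lemma \ref{l3.5} and put $g=\tr(\Pi X)$. Then, on $I$,
\begin{equation}\label{quadratic}
(g^0)^2(\cdot+i0)+(g^0)^2(\cdot-i0)=(g^+)^2+(g^-)^2.
\end{equation}
\end{lemma}

\begin{proof}
For $n\ge1$ put
\[
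g_n(z,t)=g(z,t+n\beta),\qquad Z_n(z,t)=A_n(z,t)^{-1}X(z,t+n\beta)A_n(z,t).
\]
Then $Z_n$ is holomorphic near $K$, and $g_n=\tr(\Pi Z_n)$ by \eqref{inv}. Since $\Pi$ is a projection of rank one, $\Pi Z_n\Pi=g_n\Pi$. Therefore
\begin{equation}\label{split}
g\,g_n=\tr(\Pi Z_n\Pi X)=\tr(\Pi Z_nX)-r_n,
\end{equation}
where
\[
r_n=\tr\Big(\big(\Pi A_n^{-1}\big)\,X(z,t+n\beta)\,\big(A_n(1-\Pi)\big)\,X\Big).
\]
For each fixed $n$, Lemma \ref{l3.5} applies to the matrix function $Z_nX$. Hence $\Delta[gg_n]=-\Delta[r_n]$.

By uniform hyperbolicity, $A_n(1-\Pi)$ and its adjugate $\Pi A_n^{-1}$ tend to zero as $n\to\infty$. The convergence is pointwise on $Y^0$ and uniform on $Y^\pm$. On $Y^0$, \eqref{bounds} gives $|r_n|\le C|\Im z|^{-3}$ with $C$ independent of $n$. So Lemma \ref{l3.4} yields
\begin{equation}\label{tozero}
\Delta[gg_n]\to0\quad\text{as }n\to\infty.
\end{equation}

Since $\beta$ is irrational, the averages $N^{-1}\sum_{n=1}^Ng_n$ converge pointwise to the function $\widehat g$ that equals $g^0(z)$ on $Y^0$ and $g^\pm(z)$ on $Y^\pm$. The functions $gg_n$ are bounded in $\cF$. By Lemma \ref{l3.4} and \eqref{tozero}, $\Delta[g\widehat g\,]=0$. The three means of $g\widehat g$ are $(g^0)^2$ and $(g^\pm)^2$, so this is \eqref{quadratic}.
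\end{proof}

\begin{proof}[Proof of Theorem \ref{t3.2}]
Take $X=A^{-1}\partial_zA$ and $g=\tr(\Pi X)$. By Lemma \ref{l2.5},
\begin{equation}\label{dLz}
dL(z,0)=\Re(g^0\,dz)\ \text{ on }D_+,\qquad dL(z,\pm\eps)=\Re(g^\pm\,dz)\ \text{ on }D.
\end{equation}
Define $M=g^0$ on $D_+$ and $M=g^++g^--g^0$ on $D_-$. By Lemma \ref{l3.5}, the two distributional boundary values of $M$ on $I$ agree. Hence $M$ extends holomorphically to $D$ \cite[Theorem 3.1.12]{Hor}. All boundary values in \eqref{quadratic} are therefore ordinary limits, and that identity reads
\[
0=M^2+(g^++g^--M)^2-(g^+)^2-(g^-)^2=2(M-g^+)(M-g^-)\quad\text{on }I.
\]
By the identity theorem, $M\equiv g^+$ or $M\equiv g^-$ on $D$.

Suppose $M\equiv g^+$. By \eqref{dLz}, $L(z,\eps)-L(z,0)$ is constant on $D_+$. By continuity of $L$ and Lemma \ref{l3.3}\,$(ii)$, the constant is $2\pi k\eps$. On the other hand, for $z\in D_+$ the convex function $L(z,\cdot)$ has slope at most $2\pi k$ on $[0,\eps]$ and slope zero near $0$, by Lemma \ref{l3.3}\,$(i)$ and $(iv)$. Since $k\ge1$, this gives $L(z,\eps)-L(z,0)<2\pi k\eps$, a contradiction.

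The case $M\equiv g^-$ is excluded in the same way, using $[-\eps,0]$. Thus \eqref{contra} is impossible.
\end{proof}

\begin{remark}
$(i)$ The plan of assuming an interval of spectrum and deriving an analytic continuation through it goes back to \cite{AJ09}. In \cite{GJY} it is combined with Kotani theory for the Aubry dual operator. Lemma \ref{l3.5} takes the place of that dual reflectionless property. The rank-one identity \eqref{split} takes the place of the simplicity of eigenvalues in Puig's argument \cite{Pu04}. Neither duality nor reducibility is used here, which is why $k$ and $\beta$ can be arbitrary.

$(ii)$ The homotopy assumption enters only in Lemma \ref{l3.3}\,$(iv)$, and it is needed. The clockwise rotations by the angle $E+2\pi t$ form a monotone family with $\kappa\equiv1$.
\end{remark}

The following consequence was proved for the $C^0$ topology in \cite{ABD09}.

\begin{corollary}\label{c3.8}
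Let $\beta$ be irrational. Consider $C^r(\T,\SL(2,\R))$ with $r\in\{1,2,\dots,\infty\}$, or the space of real cocycles with a bounded holomorphic extension to a fixed strip, with the uniform topology on that strip. In each of these spaces, the uniformly hyperbolic cocycles are dense among those homotopic to a constant.
\end{corollary}

\begin{proof}
Real-analytic cocycles are dense in $C^r$, so it suffices to treat a fixed strip. In that space, cocycles with positive Lyapunov exponent are dense by \cite[Theorem 1]{Av11}. Let $B$ be such a cocycle, homotopic to a constant. Then
\[
A(E,t)=\begin{pmatrix}\cos E&\sin E\\-\sin E&\cos E\end{pmatrix}B(t)
\]
satisfies Hypothesis \ref{h3.1}, and $L(E,0)>0$ for small $E$ by continuity. By Theorem \ref{t3.2} and \eqref{reg}, $A(E,\cdot)$ is uniformly hyperbolic for values of $E$ arbitrarily close to $0$.
\end{proof}

\section{Quasi-Periodic Extensions of Borg's and Hochstadt's Theorems\\ and Cantor Spectrum}\label{s4}

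We return to the operators $H_\theta$. By \eqref{mono} and the discussion preceding it, their cocycles satisfy Hypothesis \ref{h3.1} with $J=\R$.

\begin{proof}[Proof of Theorem \ref{t1.3}]
Suppose $L>0$ at an interior point of $\Sigma$. By continuity, $L>0$ on an open interval contained in $\Sigma$. By Theorem \ref{t3.2}, this interval contains a point $E$ with $\kappa(E)=0$. Then $A(E,\cdot)$ is uniformly hyperbolic by \eqref{reg}, which contradicts \eqref{johnson}. The remaining assertions follow from Theorem \ref{t2.3} and the comments after Definition \ref{d2.1}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t1.4}]
In case $(S)$, the set $\Sigma$ is bounded below, is unbounded above, and has no isolated points. If it has finitely many gaps, it is therefore of the form $\Sigma_n$. Apply Theorem \ref{t1.3} and \eqref{Gimag} to all the phases $\theta+x\nu$. It follows that the diagonal Green's function of $H_\theta$ at every point $x$ has argument $\pi/2$ a.e.\ on $\Sigma_n$. Thus $q_\theta$ is reflectionless in the sense of \cite[Definition 2.7]{BGMS}.

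Assertions $(i)$ and $(ii)$ now follow from \cite[Theorem 1.5]{BGMS} with $m=1$, together with the density of $\theta+\R\nu$ in $\Theta$. For general $n$, the reflectionless potentials with spectrum $\Sigma_n$ are the algebro-geometric ones (see \cite{Cr89}, \cite{SY95}, and \cite[Ch.\ 1]{GH03}). This gives $(iii)$.

Such potentials are given by the Its--Matveev formula $q_\theta=C-2(\ln\tau)''$. Here $\tau\not\equiv0$ is the restriction of a Riemann theta function to a line, so it is entire of order at most two. If $q_\theta$ is entire, then $\tau$ has no zeros. By Hadamard's theorem, $\tau$ is then the exponential of a polynomial of degree at most two, and $q_\theta$ is constant. This proves $(iv)$.

In case $(J)$, suppose $\Sigma=[E_0,E_1]$. By \eqref{Gimag} and the exponential Herglotz representation,
\[
G(z)=-\big((z-E_0)(z-E_1)\big)^{-1/2}
\]
for every $\theta$. Compare this with the expansion
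\[
G(z)=-z^{-1}-V(\theta)z^{-2}-\big(V(\theta)^2+a(\theta)^2+a(\theta-\alpha)^2\big)z^{-3}+O(z^{-4}).
\]
It follows that $V$ is constant and that $a^2$ is invariant under translation by $2\alpha$. Hence $a$ is constant as well.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t1.5}]
By Theorem \ref{t1.3}, the set $\{E\in\Sigma\mid L(E)>0\}$ lies in the boundary of the closed set $\Sigma$. It is therefore nowhere dense.

In situation $(i)$, the theorem of Sorets and Spencer \cite{SS91} gives $L>0$ on $\R$ for all irrational $\alpha$, once $|\lambda|>\lambda_0(v)$.

For $(ii)$ we use Herman's argument \cite{He83}. With $\zeta=e^{2\pi it}$, the matrix $\zeta^dT(E,t)$ is a polynomial in $\zeta$, and its value at $\zeta=0$ has spectral radius $|c_d|$. By subharmonicity,
\[
L(E,y)\ge2\big(\ln|c_d|+2\pi dy\big)>0,\qquad y>0.
\]
If $\kappa(E)=0$, then $L(E,0)=L(E,y)>0$ for small $y>0$. In that case $E\notin\Sigma$, by \eqref{reg} and \eqref{johnson}. By Theorem \ref{t3.2}, such $E$ are dense in $\R$.
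\end{proof}

For $V=2\lambda\cos2\pi\theta$, part $(ii)$ covers $|\lambda|\ge1$. Aubry duality identifies the spectra at $\lambda$ and $1/\lambda$ up to scaling, so the theorem of \cite{AJ09} is recovered as a special case.

It remains to prove Theorem \ref{t1.6}. The next lemma is a version of Avila's regularization of the Lyapunov exponent \cite{Av11}. We include a proof that covers both $(S)$ and $(J)$.

\begin{lemma}\label{l4.1}
Assume Hypothesis \ref{h1.2}. Let $W$ be a real trigonometric polynomial on $\Theta$ with $|W|\le1$, and let $\ell(z,s)$ be the Lyapunov exponent of the cocycle for $V+sW$ at energy $z$. Suppose that $\ell(E,s)=0$ for all real $E$ with $|E-E_*|<2r$ and all real $s$ with $|s|<s_0$, where $r,s_0>0$. Then $\ell(E,s)=0$ for all real $E,s$ with $|E-E_*|<r$ and $|s|<r/3$.
\end{lemma}

\begin{proof}
The function $\ell$ is continuous and nonnegative on $\C^2$. If $|\Im s|<\Im z$, the cocycle is uniformly hyperbolic by \eqref{green} and Lemma \ref{l2.6}. By Lemma \ref{l2.5}, $\ell$ is pluriharmonic in that region.

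Fix $E$ with $|E-E_*|<r$, and put
\[
\ell_b(\zeta)=\ell\big(E+\zeta,\,b(r^2-\zeta^2)\big),\qquad|b|<1/(3r).
\]
For real $b$, this function is harmonic in the half-disk $\{|\zeta|<r,\ \Im\zeta>0\}$, since $|\Im\zeta^2|\le2r\Im\zeta$ there. Let $\mu$ be the harmonic measure of the half-disk at $ir/2$, and let $\Gamma$ be its open semicircular arc. Then
\begin{equation}\label{harm}
\int_{[-r,r]}\ell_b\,d\mu=\ell_b(ir/2)-\int_\Gamma\ell_b\,d\mu.
\end{equation}

On $\Gamma$ and at $ir/2$ we have $|r^2-\zeta^2|\le3r\Im\zeta$. Hence the right side of \eqref{harm} is harmonic in the complex variable $b$ for $|b|<1/(3r)$. The left side is thus real-analytic for real $b$ in this range. It vanishes for small $b$, so it vanishes identically. Since $\ell_b$ is continuous and nonnegative, we conclude that $\ell(E,br^2)=\ell_b(0)=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t1.6}]
Fix rational numbers $E_*$ and $r>0$. The set of $V\in\cX$ whose spectrum contains $(E_*-2r,E_*+2r)$ is closed. By Baire's theorem, it suffices to show that this set has no interior points.

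If it has one, then it has a real-analytic interior point $V$. Put $U=(E_*-r,E_*+r)$. By Theorem \ref{t1.3}, the hypothesis of Lemma \ref{l4.1} holds for every $W$. Hence, for every real trigonometric polynomial $W$ with $\|W\|_\infty<r/3$, the Lyapunov exponent of $V+W$ vanishes on $U$. By Theorem \ref{t2.3}, the operator with potential $q_0(x)+W(x\nu)$ is reflectionless on $U$.

Choose a real function $w\not\equiv0$ with $\|w\|_\infty<r/3$. In case $(S)$ let it be continuous and supported in $[1,2]$, and in case $(J)$ let it be supported at $n=1$. The map $x\mapsto x\nu\in\Theta$ is injective. By the theorems of Tietze and Weierstrass, there are therefore real trigonometric polynomials $W_j$ with $\|W_j\|_\infty<r/3$ such that $W_j(x\nu)\to w(x)$ locally uniformly. By Lemma \ref{l2.2}, the operator with potential $q_0+w$ is reflectionless on $U$. So is the operator with potential $q_0$.

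These two operators have the same coefficients for $x\le0$, and hence the same $m_-$. By Definition \ref{d2.1}, they have the same $m_+$. But $m_+$ determines the potential for $x>0$, by the Borg--Marchenko theorem in case $(S)$ and by its continued fraction expansion in case $(J)$. Thus $w\equiv0$, a contradiction.
\end{proof}

\end{document}
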